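\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\I{{\mathbb I}}
\def\E{{\mathcal E}}
\def\W{{\mathcal W}}
\def\Q{{\mathcal Q}}
\def\Av{{\mathbb E}\,}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\diag{\operatorname{diag}}
\def\Hs{\operatorname{Hess}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{remarks}[thm]{Remarks}

\begin{document}

\title[Restriction and square functions for arbitrary signature]{Fourier restriction and sharp square function estimates for hypersurfaces of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subset\R^{d+1}$ be a compact smooth hypersurface with $d-m$ positive and $m$ negative principal curvatures. We prove that its Fourier extension operator is bounded on $L^p$ for $p>2+4/(2d-m)$. This turns out to be the exact critical exponent of the Bochner--Riesz problem for $C^2$ hypersurfaces of that signature. We also prove the sharp reverse square function estimate for all hyperbolic paraboloids, in every dimension and for all $2\le p<\infty$.
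\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S\subset \R^{d+1}$ be a compact smooth hypersurface with non-vanishing Gaussian curvature. Stein's restriction conjecture predicts that
$$
\|\widehat{f\,d\sigma}\|_{L^p(\R^{d+1})}\le C\|f\|_{L^p(S)}\qquad\text{for } p>2+2/d .
$$
The signs of the principal curvatures do not enter the conjecture, but they have shaped most of the progress beyond the Stein--Tomas exponent $2+4/d$.

For the sphere and the elliptic paraboloid the conjecture now follows from OpenAI's proof of the local smoothing conjecture \cite{OA}; see \cite{Wa} for an exposition. Temur \cite{Te} has derived the reverse square function estimate for elliptic quadrics from that work.

Less is known when both signs occur. For the saddle in $\R^3$, the range $p>10/3$ is due to Lee \cite{Le} and Vargas \cite{Va}, and the range $p>13/4$ to Cho and Lee \cite{CL} and Kim \cite{Ki}, who adapted Guth's polynomial partitioning \cite{Gu}. Buschenhenke, M\"uller and Vargas \cite{BMV} reached $13/4$ for the perturbed saddle $xy+\gamma y^3/3$; their paper is the starting point of this one. The range $p>22/7$ was obtained by Demeter and Wu \cite{DW} for the saddle and by Guo, Liu and Xi \cite{GLX} for all negatively curved surfaces.

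In higher dimensions, suppose that $m\le d/2$ principal curvatures are negative. After work of Barron \cite{Ba}, Hickman and Iliopoulou \cite{HI} reached the exponent $2+8/(3d-2m)$ for even $d$, and $2+8/(3d-2m+1)$ for odd $d$. Ballesta-Yag\"ue, Hickman and Roy \cite{BHR} have shown how Kakeya-type maximal estimates lead beyond these exponents.

\medskip
To state the results, let $\Sigma:=[-\frac12,\frac12]^d$ and $0\le m<d$. Let $\phi$ be a real $C^2$ function near $\Sigma$ {\it whose Hessian has at least $d-m$ positive eigenvalues at every point}. We call $\phi$ {\it non-degenerate} if the other $m$ eigenvalues are negative. In that case, passing to $-\phi$ if necessary, one may arrange that $m\le d/2$. Put
$$
\E f(t,x):=\int_\Sigma f(\xi)\,e^{i(x\cdot\xi-t\phi(\xi))}\,d\xi,\qquad p_m:=2+\frac4{2d-m}.
$$

\begin{thm}\label{restr}
If $\phi$ is smooth and non-degenerate, then for every $p>p_m$
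$$
\|\E f\|_{L^p(\R^{d+1})}\le C_p\|f\|_{L^p(\Sigma)}.
$$
\end{thm}

Given $R\ge1$, let $\Theta_R$ be a tiling of $\Sigma$ by congruent cubes $\theta$ of side length $\sim R^{-1/2}$. By the spectrum of a function we mean the support of its Fourier transform.

\begin{thm}\label{square}
Let $2\le p<\infty$ and
$$
\gamma(p):=\max\Big\{\frac m2\Big(\frac12-\frac1p\Big),\ \frac d4-\frac{d+1}{2p}\Big\}.
$$
For $\theta\in\Theta_R$, let $F_\theta$ be a Schwartz function with spectrum in the set $\{(\xi_0,\xi):\xi\in\theta,\ |\xi_0+\phi(\xi)|\le 1/R\}$. Then, for every $\epsilon>0$,
$$
\Big\|\sum_\theta F_\theta\Big\|_p\le C_\epsilon R^{\gamma(p)+\epsilon}\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_p .
$$
The exponent $\gamma(p)$ is optimal for all $p$ if $\phi$ is non-degenerate and its graph contains a piece of an affine $m$-plane. This covers every hyperbolic paraboloid.
\end{thm}

Fix $\chi\in C_c^\infty(\operatorname{int}\Sigma)$ and $\chi_0\in C_c^\infty(\R)$, both equal to $1$ near the origin.

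\begin{thm}\label{smooth}
Let $2\le p<\infty$. Assume that $d(\frac12-\frac1p)<2$, or that $\phi$ is smooth, and put
$$
\beta(p):=\max\Big\{\frac m2\Big(\frac12-\frac1p\Big),\ (d+1)\Big(\frac12-\frac1p\Big)-\frac12\Big\}.
$$
Then, for every $\epsilon>0$ and $R\ge 1$,
\begin{equation}\label{ls}
\Big(\frac1R\int_0^R\|e^{-it\phi(D)}\chi(D)g\|_p^p\,dt\Big)^{1/p}\le C_\epsilon R^{\beta(p)+\epsilon}\|g\|_p ,
\end{equation}
and $(\xi_0+\phi(\xi))_+^\alpha\,\chi_0(\xi_0+\phi(\xi))\,\chi(\xi)$ is a Fourier multiplier of $L^p(\R^{d+1})$ for $\alpha>\beta(p)$. For each $m\le d/2$ there is a non-degenerate $\phi\in C^2$ for which it is not a multiplier whenever $0<\alpha<\beta(p)$.
\end{thm}

\begin{remarks}
\begin{itemize}
\item[(i)] For $m\ge1$, Theorem \ref{restr} falls short of Stein's conjecture. For $d=2$ it is weaker than \cite{GLX}, and its interest lies in $d\ge3$. For instance, the exponent $3$ of \cite{HI} becomes $14/5$ when $(d,m)=(3,1)$, and $8/3$ when $(d,m)=(4,2)$.
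\item[(ii)] The two terms in $\beta(p)$ agree at $p=p_m$. So, when $m\ge 1$, the Bochner--Riesz conjecture for $C^2$ hypersurfaces is true at $p_m$ and false for $2<p<p_m$.
\item[(iii)] The two terms in $\gamma(p)$ agree at $p=2+2/(d-m)$. Theorem \ref{square} is the square function counterpart of the $\ell^2$ decoupling theorem of Bourgain and Demeter for arbitrary signature \cite{BD}. For the parabola, see \cite{Ga}.
\end{itemize}
\end{remarks}

For a tiling $\Q$ by boxes and $p\ge2$, write
$$
\|f\|_{p,\Q}:=\Big(\sum_{Q\in\Q}|Q|\Big(\frac1{|Q|}\int_Q|f|^2\Big)^{p/2}\Big)^{1/p}\le\|f\|_p .
$$
As in \cite{Gu} and \cite{BMV}, we control $f$ only through its $L^2$ averages on caps. We shall find the exact range in which a linear estimate of this kind holds.

\begin{thm}\label{local}
If $\phi$ is non-degenerate and $p=p_m$, then for every $\epsilon>0$ and every ball $B_R$ of radius $R\ge1$
$$
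\|\E f\|_{L^p(B_R)}\le C_\epsilon R^\epsilon\|f\|_{p,\Theta_R}.
$$
For paraboloids with $m\le d/2$ this fails for every $2\le p<p_m$.
\end{thm}

Theorem \ref{restr} follows by Tao's $\epsilon$-removal lemma, in the form of \cite[Theorem 5.3]{Ki}: if $\widehat{d\sigma}$ has power decay, then local $L^{p_m}\to L^{p_m}$ extension estimates with loss $R^\epsilon$, for all $\epsilon>0$, imply global $L^{p_m}\to L^p$ estimates for $p>p_m$.

\medskip
The proofs use weights which are superharmonic on quaternionic lines. The quaternionic Monge--Amp\`ere equation was brought into this subject by \cite{OA}. Proposition \ref{MA} and Subsections \ref{mono} and \ref{ellsec} should be seen as a version of that method for the Schr\"odinger equation, and we claim no novelty for them. They are proved in full, so nothing from \cite{OA} is assumed.

That method needs a definite Hessian. In the remaining $m$ directions we use only $L^2$ orthogonality, which requires the weight to be nearly constant in those directions. Thickening it anew at every scale would be too expensive. The new ingredient is the Spreading Lemma \ref{spread}: after one initial thickening, the set where the weight exceeds $h$ can be made $1/h$ times thicker at no further cost. We combine this with an induction on scales in which the weight is stopped when it becomes too large (Theorems \ref{smooth} and \ref{local}) or too small (Theorem \ref{square}).

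Throughout, $n:=d+1$ and $k:=d-m$. Points of $\R^n$ are written as $z=(t,x)=(t,x_+,x_-)$, with $x_+\in\R^k$ and $x_-\in\R^m$.

\section{Superharmonic weights}

\begin{defns}
Let $\HH$ be the quaternions, and let $\I\cong\R^3$ be the span of the imaginary units $e_1,e_2,e_3=e_1e_2$. Real matrices act on $\I^n$, and $\R^n$ is embedded in $\I^n$ by $z\mapsto ze_1$.

By $\W_n$ we denote the class of bounded continuous functions $W\ge0$ on $\I^n$ such that
$$
q\mapsto W(P+\Im(bq))
$$
is superharmonic on $\HH\cong\R^4$ for all $P\in\I^n$ and $b\in\HH^n$. For $A\in GL_n(\R)$ we put
$$
W_A(z):=\Av W(ze_1+A\mathbf g),\qquad z\in\R^n,
$$
where $\mathbf g$ is a standard Gaussian vector in $\I^n$.
\end{defns}

These classes are preserved by translations, by averaging, by composition with real (possibly rectangular) matrices, and by a simultaneous rotation of all factors $\I$. For $v\in\R^n$ the function $T\mapsto W(P+vT)$ is superharmonic on $\I$. Therefore convolution with a product of radial probability densities on $\I$ does not increase $W$. In particular, $W_{uA}\le W_A$ for $u\ge1$.

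\begin{lem}
For $W\in\W_n$, $A,B\in GL_n(\R)$, $z,z'\in\R^n$ and $Y\in\I^n$,
\begin{align}
W(ze_1+AY)&\gtrsim \frac{W_A(z)}{1+|Y|},\label{H1}\\
W_B(z')&\gtrsim\frac{W_A(z)}{1+\|A^{-1}B\|+|A^{-1}(z'-z)|}.\label{H2}
\end{align}
\end{lem}

\begin{proof}
The second estimate follows from the first, in which we may take $A=I$ and $z=0$. If $|Y|\le1$, the density of $Y+2\mathbf g$ dominates a fixed multiple of the density of $\mathbf g$. Hence $W(Y)\ge\Av W(Y+2\mathbf g)\ge cW_I(0)$.

If $u(P)=f(|P|^2)$, the Laplacian of $q\mapsto u(Y+\Im(Yq))$ at $q=0$ equals $6|Y|^2f'+4|Y|^4f''$. This is positive for $u(P)=|P|^{-1-\eta}$ with $\eta>0$. So $W-cW_I(0)u$ has no local minimum in $\{|Y|>1\}$, and is therefore non-negative there. Let $\eta\to0$.
\end{proof}

The proofs of the next two statements are postponed to Section \ref{construct}.

\begin{pro}\label{MA}
Let $z_i=(t_i,x_i)$ be finitely many points of $\R^n$, and let $\ell\ge1$. There is $W\in\W_n$ with $W\le1$ such that $W=1$ on the balls $B(z_ie_1,\ell)$ and, for all $t_0\in\R$ and $L\ge2$,
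$$
\int_{|x|\le L}W_I(t_0,x)^n\,dx\lesssim \ell^C(\log L)^d\sum_i\frac1{1+|t_i-t_0|}.
$$
\end{pro}

\begin{lem}[The Spreading Lemma]\label{spread}
For every $W\in\W_n$ with $W\le1$ there is $G\in\W_n$ with $G\le W$ such that
$$
W(P+Y)\ge\min\{G(P),1/|Y|\}\qquad\text{for all }P,Y\in\I^n,
$$
and such that $G(P)=1$ whenever $W=1$ on $B(P,2n)$.
\end{lem}

We shall use them in the following form.

\begin{cor}\label{chain}
Let $\Gamma=\diag(1,a_+I_k,a_-I_m)$ with $a_\pm\ge1$. Let $X$ be a finite disjoint union of translates of the box $\Gamma[0,1)^n$, and let $J\ge1$. Then there is a chain $G^0\le G^1\le\dots\le G^J=W\le1$ in $\W_n$ with the following properties.
\begin{itemize}
\item[a)] $G^0(ze_1+Y)=1$ for $z\in X$ and $|Y|\le1$.
\item[b)] For $j<J$, $A\in GL_n(\R)$, $z\in\R^n$ and $Y,Y'\in\I^n$,
\begin{equation}\label{S}
G^{j+1}(ze_1+AY+\Gamma Y')\gtrsim\min\Big\{\frac{G^j_A(z)}{1+|Y|},\ \frac1{|Y'|}\Big\}.
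\end{equation}
\item[c)] For $t_0\in\R$ and $L\ge2$,
\begin{align}
\int_{|x|\le L}W_\Gamma(t_0,x)^n\,dx&\lesssim J^C(\log L)^d\int_X\frac{dt\,dx}{1+|t-t_0|},\label{trace}\\
\int_{|z|\le L}W_\Gamma(z)^n\,dz&\lesssim J^C(\log L)^n|X|.\label{volume}
\end{align}
\end{itemize}
\end{cor}

\begin{proof}
By scaling we may take $\Gamma=I$. Apply Proposition \ref{MA} to the centers of the boxes, with $\ell=2n(J+1)$. Then apply Lemma \ref{spread} $J$ times to obtain $G^{J-1},\dots,G^0$. Property b) follows from \eqref{H1}, and \eqref{volume} follows by integrating \eqref{trace}.
\end{proof}

\section{Reduction to a setup suited to induction on scales}\label{setup}

Fix $\epsilon>0$ and a large dyadic number $K$, to be chosen below. Cut $\Sigma$ into $O_K(1)$ pieces of small diameter, using a smooth partition of unity in the case of Theorem \ref{smooth}. On each piece, subtract a tangent plane from $\phi$, diagonalize the Hessian at one point, and rescale parabolically. Since the Hessian is uniformly continuous, we may then assume that, near $\Sigma$,
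\begin{equation}\label{normal}
|\nabla\phi|\lesssim1,\qquad\|\nabla^2\phi-\Lambda\|\le K^{-2},\qquad \Lambda=\diag(I_k,\Lambda'),
\end{equation}
where $\Lambda'$ is a constant symmetric matrix with $\|\Lambda'\|\le1$. In the non-degenerate case we take $\Lambda'=-I_m$. Changing $R$ by a factor $O_K(1)$, we may also assume that
$$
R=N^2,\qquad N=K^J .
$$
Each new cube of side length $1/N$ meets $O_K(1)$ images of old cubes, and conversely. So all of this costs only a constant depending on $K$.

For $\sigma=K^j$, tile $\Sigma$ by cubes $\tau$ of side length $1/\sigma$, with centers $\xi_\tau$. Put
$$
A_\tau(t,x):=\big(\sigma^2t,\ \sigma x+\sigma^2t\,\nabla\phi(\xi_\tau)\big),\qquad W_\tau:=W_{A_\tau}.
$$
The letter $\theta$ is reserved for cubes of side length $1/N$. A family of Schwartz functions $F_\theta$ is {\it admissible} if the spectrum of $F_\theta$ lies in
$$
\big\{(\xi_0,\xi):\ |A_\theta^{T}(\xi_0+\phi(\xi_\theta),\,\xi-\xi_\theta)|\le C_0\big\},
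$$
where $C_0$ does not depend on $K$. The functions $F_\tau:=\sum_{\theta\subset\tau}F_\theta$ then satisfy the same condition for $\tau$, with a constant $O(C_0+1)$. We write $F:=F_\Sigma$.

All our estimates will come from the following inductive step.

\begin{pro}\label{step}
Let $G,G'$ be consecutive members of a chain from Corollary \ref{chain}. Let $\tau$ have side length $1/\sigma\ge K/N$, and let $Z\subset\R^n$ be a measurable set on which
\begin{equation}\label{hyp}
G_\tau\le \frac{a_-}{K\sigma}.
\end{equation}
Put $\zeta(z):=\big(1+K^{-2}\dist(A_\tau^{-1}z,A_\tau^{-1}Z)\big)^{-2n}$. Then, for every admissible family,
$$
\int_Z|F_\tau|^2\,G_\tau\le C\log K\sum_{\tau'\subset\tau}\int|F_{\tau'}|^2\,G'_{\tau'}\,\zeta .
$$
Here $\tau'$ runs over the cubes of side length $1/(K\sigma)$, and $C$ depends only on $d$ and $C_0$.
\end{pro}

The proof is given in Section \ref{proofstep}. We now choose $K$ so that $C\log K\le K^\epsilon$. Then $J$ successive applications of the proposition lose at most $N^\epsilon$. In the next section, implicit constants may depend on $K$; such constants are never iterated over the $J$ scales.

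\section{Proofs of Theorems \ref{local}, \ref{smooth} and \ref{square}}

For $p>2$ let $r$ be the exponent dual to $p/2$, so that $1/r=1-2/p$. Note that $p=p_m$ corresponds to $r=n-m/2$.

We shall use the following consequence of decreasing rearrangement. Let $B$ be a union of at most $R^C$ congruent boxes of a tiling $\Q$. If
\begin{equation}\label{test}
\int_X|F|^2\le A\,|X|^{1/r}\quad\text{for all unions $X\subset B$ of boxes of $\Q$,}
\end{equation}
then $\|1_BF\|_{p,\Q}^2\lesssim A\log R$. Also, if $F$ has spectrum in a fixed ball and $\Q$ consists of unit cubes, then $\|F\|_p\lesssim\|F\|_{p,\Q}$ by Bernstein's inequality.

\subsection{Stopping where the weight is large}

Let $X\ne\emptyset$ be a finite union of unit lattice cubes, and let $\lambda\in[1/R,1]$ be dyadic. Put $a_+=1$ and $a_-=\lceil K(C_1\lambda R)^{1/2}\rceil$, where $C_1$ is a large constant. Cover $X$ by disjoint translates of $\Gamma[0,1)^n$ of total measure
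\begin{equation}\label{cost}
\lesssim(\lambda R)^{m/2}|X|.
\end{equation}
Let $G^0\le\dots\le G^J=W$ be the chain associated with this cover. It depends on $X$ and $\lambda$.

\begin{lem}\label{large}
For every admissible family,
$$
\int_X|F|^2\lesssim R^\epsilon\lambda\sum_\theta\|F_\theta\|_2^2+R^d\sum_\theta\int_{\{W_\theta>\lambda\}}|F_\theta|^2 .
$$
\end{lem}

\begin{proof}
By Corollary \ref{chain} a), the left-hand side is $\lesssim\int|F|^2G^0_\Sigma$. For $\tau$ of side length $1/\sigma=K^{-j}$ with $j<J$, let $Z:=\{G^j_\tau\le C_1\lambda R/\sigma^2\}$. As $G^j\le1$, on $Z$ we have $G^j_\tau\le(C_1\lambda R)^{1/2}/\sigma$. Thus \eqref{hyp} holds.

If $\theta\subset\tau$, then $\|A_\tau^{-1}A_\theta\|\lesssim R/\sigma^2$. By \eqref{H2} and $W\ge G^j$, it follows that $W_\theta>\lambda$ outside $Z$, provided $C_1$ is large. We use Proposition \ref{step} on $Z$, and the Cauchy--Schwarz inequality outside $Z$. This gives
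$$
\int|F_\tau|^2G^j_\tau\le K^\epsilon\sum_{\tau'\subset\tau}\int|F_{\tau'}|^2G^{j+1}_{\tau'}+N^d\sum_{\theta\subset\tau}\int_{\{W_\theta>\lambda\}}|F_\theta|^2 .
$$
Iterate, and at the last scale use $W_\theta\le\lambda+1_{\{W_\theta>\lambda\}}$.
\end{proof}

\subsection{The estimate in Theorem \ref{local}}

Let $p=p_m$, and let $B_R$ be centered at the origin. Choose a Schwartz function $\eta$ with spectrum in the unit ball and with $|\eta|\ge1$ on the unit ball. The functions $F_\theta:=\eta(\cdot/R)\,\E(f1_\theta)$ form an admissible family, and $\|F_\theta\|_2^2\lesssim R\|f1_\theta\|_2^2$. They are negligible outside $B(0,R^{3/2})$. So it suffices to verify \eqref{test} for unions $X\subset B(0,2R^{3/2})$ of unit cubes, with $A\lesssim R^{C\epsilon}\|f\|^2_{p,\Theta_R}$.

Call $\theta$ {\it $\lambda$-bad} if $W_\theta(z)>\lambda$ for some $|z|\le R^{3/2}$, and let $\Omega_\lambda$ be the union of the $\lambda$-bad cubes. If $f$ vanishes on $\Omega_\lambda$, the last term in Lemma \ref{large} is negligible, and so
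\begin{equation}\label{good}
\int_X|F|^2\lesssim R^\epsilon\lambda R\,\|f\|_2^2 .
\end{equation}

Let $\theta$ be $\lambda$-bad, with $z$ as above, and let $|v-\nabla\phi(\xi_\theta)|\le c/N$. The point $z'=(R^2,R^2v)$ satisfies $|A_\theta^{-1}(z'-z)|\lesssim R$, and $\|A_\theta^{-1}\Gamma\|\lesssim1$. Hence $W_\Gamma(z')\gtrsim\lambda/R$ by \eqref{H2}. Because $\phi$ is non-degenerate, these balls of vectors $v$ are disjoint for different $\theta$. So \eqref{trace} with $t_0=R^2$ and \eqref{cost} give
$$
(\lambda/R)^n R^{2d}\,|\Omega_\lambda|\lesssim R^\epsilon(\lambda R)^{m/2}|X|\,R^{-2}.
$$
Since $r=n-m/2$, this says that
\begin{equation}\label{bad}
|\Omega_\lambda|\lesssim R^\epsilon(\lambda R)^{-r}|X| .
\end{equation}

No cube is $1$-bad. Assign to each $\theta$ the least dyadic $\lambda\ge1/R$ for which it is not $\lambda$-bad, and split $f=\sum_\lambda f_\lambda$ accordingly. If $\lambda>1/R$, then $f_\lambda$ is supported in $\Omega_{\lambda/2}$. So for every $\lambda$, including $\lambda=1/R$, the cubes which carry $f_\lambda$ obey the bound \eqref{bad}. By H\"older's inequality,
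$$
\lambda R\,\|f_\lambda\|_2^2\lesssim R^\epsilon|X|^{1/r}\|f\|_{p,\Theta_R}^2 .
$$
We apply \eqref{good} to each $f_\lambda$ and sum over the $O(\log R)$ values of $\lambda$. This proves \eqref{test}.
\qed

\subsection{The estimates in Theorem \ref{smooth}}

Let $\Q$ be the tiling of $\R^d$ by cubes of side length $N$, and let $u(t):=e^{-it\phi(D)}\chi(D)g$. The estimate \eqref{ls} follows by summing
\begin{equation}\label{ls2}
\|u\|_{L^p([R,K^2R]\times\R^d)}\lesssim R^{1/p+\beta(p)+C\epsilon}\|g\|_{p,\Q}
\end{equation}
over the scales $R$. The interval $0\le t\le1$ is covered by the last step below, with $N=1$.

Assume first that
\begin{equation}\label{sym}
|\partial^\nu\phi|\lesssim_\nu N^{|\nu|-2}\qquad\text{for }|\nu|\ge2 .
\end{equation}
Split $\chi=\sum_\theta\chi_\theta$ smoothly. Put $F_\theta:=\eta(t/R)e^{-it\phi(D)}\chi_\theta(D)g$, where $\eta$ is a Schwartz function with spectrum in $[-1,1]$ and $|\eta|\ge1$ on $[0,2K^2]$. This family is admissible, and integration by parts gives, for every $A$,
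\begin{equation}\label{kernel}
|F_\theta(z)|\lesssim_A N^{-d}\int\big(1+|A_\theta^{-1}(z-(0,x'))|\big)^{-A}|g(x')|\,dx' .
\end{equation}
Summing over $\theta$ proves \eqref{ls2} for $p=\infty$. The case $p=2$ is Plancherel's theorem. By interpolation, it remains to treat $p=p_m$. In view of \eqref{kernel} we may assume that $g$ is supported in $B(0,R)$, and test on unions $X$ of unit cubes in $\{R/2\le t\le 2K^2R,\ |x|\lesssim R\}$.

Call $Q\in\Q$ $\lambda$-bad if there are $\theta$, $z$ and $x'\in Q$ such that $W_\theta(z)>\lambda$ and $|A_\theta^{-1}(z-(0,x'))|\le R^\epsilon$. If $g$ vanishes on all $\lambda$-bad cubes, then Lemma \ref{large} and \eqref{kernel} give $\int_X|u|^2\lesssim R^\epsilon\lambda R\|g\|_2^2$.

On a $\lambda$-bad cube, $W_\Gamma(0,\cdot)\gtrsim R^{-\epsilon}\lambda$ by \eqref{H2}. So by \eqref{trace} with $t_0=0$, the $\lambda$-bad cubes which meet $B(0,R)$ have total measure
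$$
\lesssim R^{C\epsilon}\lambda^{-n}(\lambda R)^{m/2}|X|/R=R^{C\epsilon}\lambda^{-r}R^{m/2-1}|X| .
$$
For $\lambda=1/R$ the right-hand side is at least $R^d$. Splitting $g$ as we split $f$ above, we find that
$$
\int_X|u|^2\lesssim R^{C\epsilon}R^{1+(m/2-1)/r}|X|^{1/r}\|g\|^2_{p,\Q}.
$$
Since $1+(m/2-1)/r=2/p+2\beta(p)$, this proves \eqref{ls2} under \eqref{sym}, and in particular for smooth $\phi$.

Now let $\phi$ be only $C^2$. Let $\phi_N$ be its convolution with an even mollifier at scale $1/N$; it satisfies \eqref{normal} and \eqref{sym}. Put $\mu:=R(\phi-\phi_N)\tilde\chi$, where the cutoff $\tilde\chi$ equals $1$ on the support of $\chi$. Then $|\partial^\nu\mu|\lesssim N^{|\nu|}$ for $|\nu|\le2$. Hence $\mu=\sum_{j\ge0}\mu_j$, where $\|\mu_j\|_\infty\lesssim4^{-j}$ and the kernel of $\mu_j(D)$ is supported in $\{|x|\lesssim2^jN\}$. With respect to $\|\cdot\|_{p,\Q}$, the operator $\mu_j(D)$ therefore has norm $\lesssim4^{-j}2^{jd(1/2-1/p)}$. So $\mu(D)$ is bounded if $d(\frac12-\frac1p)<2$, and \eqref{ls2} follows from
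$$
e^{-it\phi}\chi=\sum_{l\ge0}\frac{(-it/R)^l}{l!}\,e^{-it\phi_N}\chi\,\mu^l .
$$

Finally, the Bochner--Riesz multiplier is a sum over dyadic $R$ of terms $R^{-\alpha}\kappa(R(\xi_0+\phi(\xi)))\chi(\xi)$, with $\kappa$ in a bounded subset of $C_c^\infty(\R)$. Such a term acts by
$$
g\mapsto R^{-\alpha}\int R^{-1}\check\kappa(s/R)\,e^{-is\phi(D)}\chi(D)g(t-s,\cdot)\,ds .
$$
By H\"older's inequality in $s$ and \eqref{ls}, its norm on $L^p$ is $\lesssim R^{\beta(p)+\epsilon-\alpha}$.
\qed

\subsection{Stopping where the weight is small: the estimate in Theorem \ref{square}}

We may assume that $p>2$. Let $\Q(a,b)$ be the tiling of $\R^n$ by boxes with side lengths $1$ in $t$, $a$ in $x_+$, and $b$ in $x_-$. Let $S_\sigma:=(\sum_\tau|F_\tau|^2)^{1/2}$, where $\tau$ runs over the cubes of side length $1/\sigma$. Note that $4\gamma(p)=\max\{m,n-r\}/r$.

\begin{lem}\label{small}
Let $a$ and $M$ be powers of $K$, and let $N=aM$. Then, for every admissible family,
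$$
\|S_a\|_{p,\Q(a,N)}\lesssim N^{C\epsilon}M^{2\gamma(p)}\|S_N\|_{p,\Q(N,NM)} .
$$
\end{lem}

This implies the theorem. Indeed, fix a large integer $l$. In Section \ref{setup} we may arrange that $R^{1/2}=M^l$. Bernstein's inequality gives $\|F\|_p\lesssim M^m\|S_1\|_{p,\Q(1,M)}$. Applying the lemma with $a=1,M,\dots,M^{l-1}$, we arrive at
$$
\|F\|_p\lesssim R^{m/(2l)+Cl\epsilon+\gamma(p)}\|S_{R^{1/2}}\|_p .
$$
It remains to take $l$ large, and then $\epsilon$ small.

\begin{proof}[Proof of Lemma \ref{small}]
Let $X$ be a union of boxes of $\Q(a,N)$ in $B:=[0,N^2)^n$. Take a chain $G^0\le\dots\le G^{J+1}=W$ for $X$, with $a_+=a$ and $a_-=N$. Put $h:=c/M$, with $c$ so small that $G^0_\Sigma>c$ on $X$.

We define two functions which are constant on the boxes of $\Q':=\Q(N,NM)$. On each such box, let $V$ be the infimum of $W_\Gamma$, and put
$$
U_1:=h\min\{1,V/h\}^{2n}.
$$
Let $U_2$ be the supremum over the box of $\max_\theta G^J_\theta1_{\{G^J_\theta>h\}}$. We claim that, for every admissible family,
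\begin{equation}\label{claim}
\int_X|F|^2\lesssim N^{2\epsilon}\sum_\theta\int|F_\theta|^2(U_1+U_2).
\end{equation}

For $\tau$ of side length $1/\sigma=K^{-j}$, let $Z_\tau:=\{G^j_\tau>h\}$. If $j<J$, then \eqref{hyp} holds everywhere, because $K\sigma\le N=a_-$. So Proposition \ref{step} gives
\begin{equation}\label{iter}
\int_{Z_\tau}|F_\tau|^2G^j_\tau\le K^\epsilon\sum_{\tau'\subset\tau}\Big(\int_{Z_{\tau'}}|F_{\tau'}|^2G^{j+1}_{\tau'}+h\int|F_{\tau'}|^2\zeta\Big).
\end{equation}
We iterate the first term, starting from $\tau=\Sigma$. At the last scale it is controlled by $U_2$.

The second term can be taken to the last scale at once. Let $\delta(z):=1+\dist(A_\tau^{-1}z,A_\tau^{-1}Z_\tau)$, so that $\zeta\lesssim\delta^{-2n}$. If $y\in\R^d$ and $z'$ lies in the box of $\Q'$ containing $z+(0,y)$, then $|\Gamma^{-1}(z'-z)|\lesssim M(1+|y|/N)$. Apply \eqref{S} with $A=A_\tau$ at a point $z_0\in Z_\tau$ for which $|A_\tau^{-1}(z-z_0)|\le\delta(z)$. We get
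$$
W_\Gamma(z')\gtrsim\min\Big\{\frac h{\delta(z)},\ \frac1{M(1+|y|/N)}\Big\}\gtrsim\frac h{\delta(z)(1+|y|/N)} .
$$
Hence $h\zeta(z)\lesssim(1+|y|/N)^{2n}U_1(z+(0,y))$. The orthogonality Lemma \ref{orth}, used in all $d$ space variables, then yields
$$
h\int|F_{\tau'}|^2\zeta\lesssim\sum_{\theta\subset\tau'}\int|F_\theta|^2U_1 .
$$
Summing over the $J$ scales in \eqref{iter} proves \eqref{claim}.

\smallskip
Next we estimate $U_1$ and $U_2$ in $L^r$. Clearly $U_1^r\le h^{r-n}W_\Gamma^n$. Suppose that $G^J_\theta(z)>\lambda$ for some dyadic $\lambda\in[h/2,1]$. By \eqref{S} with $A=A_\theta$, we have $W_\Gamma\gtrsim\lambda$ on the whole box of $\Q(N,N/\lambda)$ which contains $z$. The volume of a box of $\Q'$ is $(\lambda M)^m$ times the volume of that box. So \eqref{volume} gives, for $L\ge N^2$,
$$
|\{U_2>\lambda\}\cap B(0,L)|\lesssim(\log L)^C(\lambda M)^m\lambda^{-n}|X| .
$$
Multiply by $\lambda^r$ and sum over $\lambda$. The largest term occurs at $\lambda\sim1$ or at $\lambda\sim1/M$, and therefore
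\begin{equation}\label{Ur}
\int_{|z|\le L}(U_1+U_2)^r\lesssim(\log L)^CM^{\max\{m,n-r\}}|X| .
\end{equation}

Let $\eta_B$ be a Schwartz function adapted to $B$, with $|\eta_B|\ge1$ on $B$ and spectrum in $B(0,N^{-2})$. For each $\tau$ of side length $1/a$, apply \eqref{claim} to the family $(\eta_BF_\theta)_{\theta\subset\tau}$, and sum over $\tau$. By H\"older's inequality, \eqref{Ur} and the decay of $\eta_B$,
$$
\int_XS_a^2\lesssim N^{3\epsilon}M^{4\gamma(p)}|X|^{1/r}\,\big\||\eta_B|^{1/2}S_N\big\|_{p,\Q'}^2 .
$$
This is \eqref{test} for $S_a$ on $B$. The same holds for all lattice translates of $B$, and the lemma follows by summing $p$-th powers.
\end{proof}

\subsection{Sharpness}

For $m\le d/2$, write $\xi=(\xi',\xi'',\xi''')\in\R^m\times\R^m\times\R^{d-2m}$, and let $\phi_0(\xi):=\xi'\cdot\xi''+|\xi'''|^2/2$.

\smallskip
\noindent{\bf Theorem \ref{local}.} Let $\phi=\phi_0$, and let $f$ be the indicator function of $\{|\xi'|\le\frac14,\ |\xi''|\le R^{-1},\ |\xi'''|\le R^{-1/2}\}$. Then $|\E f|\gtrsim R^{-d/2}$ on a subset of $B_R$ of measure $\sim R^{1+d/2}$, whereas $\|f\|_{p,\Theta_R}\lesssim R^{-m/4-(d-m)/(2p)}$. This forces $p\ge p_m$.

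\smallskip
\noindent{\bf Theorem \ref{square}.} First let $\widehat{F_\theta}\ge0$ be a bump function adapted to its cap, with $F_\theta(0)=1$. Then $|F|\gtrsim N^d$ near the origin. The square function is $\lesssim N^{d/2}(1+|z|/N)^{-d/2}$, so its $L^p$ norm is $\lesssim N^{d/2+n/p}$ for $p>2n/d$. This gives the second term of $\gamma(p)$ whenever that term is positive.

Now suppose that the surface contains a piece of an $m$-plane $\Pi$. For $\sim N^m$ caps along $\Pi$, let $\widehat{F_\theta}$ be the product of a non-negative bump of width $c/N$ in $\Pi$ and a fixed narrow bump in the transversal variables. The transversal factor cancels from the inequality. The remaining factors have norms $\gtrsim N^m$ on the left and $\lesssim N^{m/2+m/p}$ on the right. This gives the first term of $\gamma(p)$.

\smallskip
\noindent{\bf Theorem \ref{smooth}.} The second term of $\beta(p)$ is the classical necessary condition, given by the decay of the kernel, for any surface containing a smooth non-degenerate piece. For the first term let $m\ge1$. Choose disjoint cubes $I_l\subset(0,\frac12)^m$ of side length $\sim2^{-l}$ which tend to the origin. Let $N_l:=2^{2^l}$, and let $\kappa\ge0$ be a bump function supported in $(-\frac12,\frac12)^m$. Put
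$$
\phi:=\phi_0+h(\xi'),\qquad h:=\sum_l2^{-l}N_l^{-2}\,\widehat{g_l},\qquad \widehat{g_l}(\xi'):=\sum_j\pm\,\kappa(N_l\xi'-j).
$$
The last sum runs over the $N_l^{m-o(1)}$ indices $j\in\mathbb Z^m$ for which the bump is supported in $I_l$. Then $\phi$ is $C^2$ and non-degenerate, and it equals $\phi_0$ where $\xi'_1<0$.

By the Salem--Zygmund inequality, we can choose the signs so that $|\sum_j\pm e^{ij\cdot x}|\le N_l^{m/2+o(1)}$ for all $x$, and so that at least half of them are positive. Then $\|g_l\|_p\le N_l^{m/p-m/2+o(1)}$. On the other hand, $h_+^\alpha\,\widehat{g_l}$ is non-negative and has integral $N_l^{-2\alpha-o(1)}$. Hence $\|h_+^\alpha(D)g_l\|_p\ge N_l^{-2\alpha-o(1)}$.

If the Bochner--Riesz multiplier is bounded on $L^p$, then by de Leeuw's theorem so is its restriction to $\{\xi_0=0,\ \xi''=0,\ \xi'''=0\}$. Near the origin this restriction is $h_+^\alpha$. Thus $\alpha\ge\frac m2(\frac12-\frac1p)$.
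\qed

\section{Proof of Proposition \ref{step}}\label{proofstep}

In this section all implicit constants are independent of $K$.

\subsection{A superharmonic quantity for the Schr\"odinger equation}\label{mono}

Let $\psi$ solve $i\partial_t\psi+\frac12\Delta\psi=0$ on $\R^{1+k}$ with Schwartz data. Let
$$
\mu(a,v):=(2\pi)^{-k}\int\psi(0,a+w/2)\overline{\psi(0,a-w/2)}\,e^{-iv\cdot w}\,dw
$$
be the Wigner function of the data. For $T\in\I$ with $s:=\dist(T,\R e_1)>0$, and for $Z\in\I^k$, put
$$
\rho(T,Z):=(\pi s)^{-3k/2}\iint e^{-|Z-ae_1-vT|^2/s}\,\mu(a,v)\,da\,dv .
$$
This function is invariant under simultaneous rotations about the $e_1$-axis, and $\int\rho\,dZ=\|\psi(0)\|_2^2$.

The Wigner function of $\psi(t)$ is $\mu(x-tv,v)$. So for $T=te_1+se_2$ and $Z=xe_1+ye_2+\omega e_3$, the usual formula for the Husimi function gives
\begin{equation}\label{husimi}
\rho=c_k\,s^{-2k}e^{-|\omega|^2/s}\Big|\int\psi(t,x')\,e^{-|x'-x|^2/(2s)-iy\cdot x'/s}\,dx'\Big|^2 .
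\end{equation}
In particular $\rho\ge0$. Completing the square, we see that
\begin{equation}\label{entire}
\rho=e^{-(|y|^2+|\omega|^2)/s}\,|\Psi(x-iy)|^2,
\end{equation}
where $\Psi$ is an entire function depending on $T$.

\begin{lem}\label{super}
Let $V\in\W_{k+1}$ be smooth, with bounded derivatives. Then $\Phi(T):=\int V(T,Z)\rho(T,Z)\,dZ$ is superharmonic on $\I\setminus\R e_1$.
\end{lem}

\begin{proof}
Let $\nabla_j=\sum_\alpha e_\alpha\partial/\partial Z_{j\alpha}$ for $0\le j\le k$, where $Z_0:=T$. We describe a constant coefficient operator by its symbol, that is, by its action on $e^{\zeta\cdot P}$ with $\zeta\in\I^{k+1}$. The Laplacian of $q\mapsto V(P+\Im(bq))$ at $q=0$ has symbol $|\sum_j\zeta_jb_j|^2$. Hence
\begin{equation}\label{psh}
\Re\sum_{j,l=0}^k(\overline{\nabla}_l\nabla_jV)\,b_j\overline{b_l}\le0\qquad\text{for all }b\in\HH^{k+1}.
\end{equation}

By rotation, it suffices to compute $\Delta\Phi$ at $T=te_1+se_2$. There $s$ has gradient $e_2$ and Laplacian $1/s$. We have
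$$
\Phi(T)=\iint\big(e^{(s/4)\Delta_Z}V\big)(T,ae_1+vT)\,\mu(a,v)\,da\,dv .
$$
Write $\zeta'=(\zeta_1,\dots,\zeta_k)$. By the chain rule, applying $\Delta_T$ to the integrand amounts to applying to $V$ the operator with symbol
$$
\Big|\zeta_0+\sum_{j\ge1}v_j\zeta_j+\frac{|\zeta'|^2}4e_2\Big|^2+\frac{|\zeta'|^2}{4s}
=\Re\sum_{j,l=0}^k\overline{\zeta_l}\,\zeta_j\,\beta_j\overline{\beta_l}+\frac{|\zeta'|^2}{4s}.
$$
Here $\beta_0=1$ and $\beta_j=v_j-\zeta_je_2/4$, and we used that $\zeta_j^2=-|\zeta_j|^2$.

We leave the derivatives $\overline{\zeta_l}\zeta_j$ on $V$, and move those in $\beta_j\overline{\beta_l}$ onto the Gaussian by integrating by parts. On the Gaussian, multiplication by $v_j$ agrees with the operator $y_j/s+\frac12\partial_{y_j}$. Put $B_0:=1$ and, for $j\ge1$,
$$
B_j:=\frac{y_j}s+\frac12\partial_{y_j}+\frac14\nabla_je_2=\frac{y_j}s+\frac14\big(\partial_{y_j}+e_3\partial_{x_j}-e_1\partial_{\omega_j}\big).
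$$
For $j,l\ge1$, the factor $\beta_j\overline{\beta_l}$ turns into $B_j\overline{B_l}-\delta_{jl}/(4s)$. The correction is the commutator of $-\frac14\partial_{y_l}$ with $y_j/s$, and it cancels the term $|\zeta'|^2/(4s)$. Thus
\begin{equation}\label{lap}
\Delta\Phi(T)=\int\Re\sum_{j,l=0}^k(\overline{\nabla}_l\nabla_jV)\,\big(B_j\overline{B_l}\rho\big)\,dZ .
\end{equation}

If $\psi\ne0$, then $\rho>0$ almost everywhere. Where $\rho>0$, the function $H:=\log|\Psi(x-iy)|^2$ is pluriharmonic, and \eqref{entire} gives $\overline{B_l}\rho=\rho\,\overline{b_l}$ with $b_0=1$ and
$$
\overline{b_l}=\frac{y_l-e_1\omega_l}{2s}+\frac14(\partial_{y_l}-e_3\partial_{x_l})H\qquad(l\ge1).
$$
The operator $\partial_{y_j}+e_3\partial_{x_j}-e_1\partial_{\omega_j}$ annihilates the first summand because $1+e_1^2=0$. It annihilates the second because $H$ is pluriharmonic. Therefore $B_j\overline{B_l}\rho=\rho\,b_j\overline{b_l}$. Now \eqref{psh} and \eqref{lap} give $\Delta\Phi\le0$.
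\end{proof}

\subsection{A weighted estimate for the elliptic paraboloid}\label{ellsec}

\begin{lem}\label{elliptic}
Let $u$ run over a $1/K$-separated subset of a fixed ball in $\R^k$, and put $A_u(t,x):=(K^2t,Kx+K^2tu)$. Let $F_u$ be Schwartz functions on $\R^{1+k}$ with spectra in
$$
\big\{(\xi_0,\xi):\ |\xi-u|\lesssim K^{-1},\ \big|\xi_0+|\xi|^2/2\big|\lesssim K^{-2}\big\}.
$$
Then, for every $V\in\W_{k+1}$,
$$
\int\Big|\sum_uF_u\Big|^2V_I\lesssim\log K\sum_u\int|F_u|^2V_{A_u}.
$$
\end{lem}

\begin{proof}
By mollification and dominated convergence, we may assume that $V$ is as in Lemma \ref{super}. First let $\psi=\sum_u\psi_u$, where the $\psi_u$ solve the Schr\"odinger equation and have Schwartz data with spectra in $\{|\xi-u|\lesssim1/K\}$. We show that
\begin{equation}\label{hom}
\int_{|t|\le K^2}\int|\psi|^2V_I\,dx\,dt\lesssim K^2\log K\sum_u\int|\psi_u(0,a)|^2V_{A_u}(0,a)\,da .
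\end{equation}

The function $\Phi$ is bounded and non-negative, and a line in $\R^3$ is polar. So $\Phi$ extends superharmonically to $\I$. By the Riesz decomposition, it is the sum of a non-negative constant and the Newtonian potential of a positive measure (see \cite{AG} for both facts). Let $\nu$ be the normalized surface measure on the cylinder $\{s=1,\ |t|\le K^2\}$. Its potential at a point $T'$ is $\lesssim\log K/(K^2+|T'|)$. This is $\lesssim\log K/|T-T'|$ whenever $|T|\lesssim K^2$. Consequently,
\begin{equation}\label{green}
\int\Phi\,d\nu\lesssim\log K\cdot\Phi(T)\qquad\text{if }|t|\le K^2\text{ and }K^2\le s\le2K^2 .
\end{equation}

Consider the left-hand side. If $s=1$ and $|y|,|\omega|\le1$, then $V(T,Z)\gtrsim V_I(t,x)$ by \eqref{H1}. By \eqref{husimi}, $\rho$ is then comparable to $|e^{-|D-y|^2/2}\psi(t)|^2(x)$. Since $\psi(t)$ has bounded spectrum, it is recovered from $e^{-|D-y|^2/2}\psi(t)$ by convolution with a Schwartz function, uniformly in $y$. With \eqref{H2} this gives
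$$
\Phi(T)\gtrsim\int|\psi(t,x)|^2V_I(t,x)\,dx\qquad\text{when } s=1 .
$$

For the right-hand side of \eqref{green}, note that on the spectrum of $\psi_u(0)$ the multiplier $e^{-it|\xi|^2/2-s|\xi-y/s|^2/2}$ is given by a kernel bounded by
$$
C_AK^{-k}(1+|x-tu|/K)^{-A}(1+|y-su|/K)^{-A}.
$$
So \eqref{husimi} and the Cauchy--Schwarz inequality yield
$$
\rho(T,Z)\lesssim_A\sum_u\int|\psi_u(0,a)|^2K^{-3k}\big(1+|Z-ae_1-uT|/K\big)^{-A}\,da .
$$
Average over the admissible points $T$ in \eqref{green}, and write $(T,Z)=(0,a)e_1+A_uY$. For fixed $u$ and $a$, the function $V$ is then integrated against a density $\lesssim(1+|Y|)^{-A}$. For large $A$ the result is $\lesssim\sum_{j\ge0}2^{-j}V_{2^jA_u}(0,a)\lesssim V_{A_u}(0,a)$. This proves \eqref{hom}, and the same estimate holds with any other initial time.

Now let $\mathcal L:=i\partial_t+\frac12\Delta$. On each time interval of length $K^2$, apply Duhamel's formula to $\sum_uF_u$, use Minkowski's inequality and \eqref{hom}, and average over the initial time. Summing over the intervals, we obtain
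$$
\int\Big|\sum_uF_u\Big|^2V_I\lesssim\log K\sum_u\int\big(|F_u|^2+|K^2\mathcal LF_u|^2\big)V_{A_u}.
$$
The function $K^2\mathcal LF_u$ is the convolution of $F_u$ with a kernel bounded by $C_A|\det A_u|^{-1}(1+|A_u^{-1}z|)^{-A}$. By \eqref{H2}, its contribution is bounded by that of $F_u$.
\end{proof}

\subsection{Completing the proof of Proposition \ref{step}}

Change variables by $A_\tau$, and remove a modulation. Then $A_\tau$ becomes the identity, and $\Gamma$ acts on the variables $x_-$ as multiplication by $a_-/\sigma$. The cubes $\tau'$ become cubes of side length $1/K$, with centers $(u,w)\in\R^k\times\R^m$. By \eqref{normal}, the spectrum of $F_{u,w}:=F_{\tau'}$ lies in
\begin{equation}\label{spec}
\big\{|\xi-(u,w)|\lesssim K^{-1},\ |\xi_0+\tfrac12\xi\cdot\Lambda\xi|\lesssim K^{-2}\big\}.
\end{equation}
By \eqref{normal} and \eqref{H2}, $G'_{\tau'}$ is comparable to $G'_{A_{u,w}}$, where
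$$
A_{u,w}(t,x):=\big(K^2t,\ Kx+K^2t\,(u,\Lambda'w)\big).
$$

It suffices to prove the estimate without the factor $\zeta$. Indeed, for each lattice cube $Q$ of side length $K^2$, choose a Schwartz function $\eta_Q$ adapted to $Q$, with $|\eta_Q|\ge1$ on $Q$ and spectrum in $B(0,K^{-2})$. Apply the estimate to the functions $\eta_QF_{u,w}$, which still satisfy \eqref{spec}. Then sum over the cubes $Q$ which meet $Z$; for these, $\sum_Q|\eta_Q|^2\lesssim\zeta$.

\smallskip
\noindent{\bf Step 1. The variables $x_-$.} Let $B:=\diag(1,I_k,KI_m)$. For $z\in Z$ and $y\in\R^m$, \eqref{S} and \eqref{hyp} show that
$$
G'_B(z+(0,0,y))\gtrsim\min\Big\{G_I(z),\ \frac{a_-/\sigma}{K+|y|}\Big\}\ge\frac{G_I(z)}{1+|y|/K}.
$$
Put $F_w:=\sum_uF_{u,w}$. Lemma \ref{orth}, used in the variables $x_-$, gives
\begin{equation}\label{minus}
\int_Z|F_\tau|^2G_I\lesssim\sum_w\int|F_w|^2G'_B .
\end{equation}

\noindent{\bf Step 2. The variables $x_+$.} Fix $w$ and $c\in\R^m$, and define $V\in\W_{k+1}$ by
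$$
V(T,P_+):=\Av G'\big(T,\ P_+,\ ce_1+(\Lambda'w)T+K\mathbf g_-\big),
$$
where $\mathbf g_-$ is a standard Gaussian vector in $\I^m$. At the point $z=(t,x_+,c+t\Lambda'w)$ we have
$$
V_{A_u}(t,x_+)=G'_{A_{u,w}}(z),\qquad V_I(t,x_+)\sim G'_B(z),
$$
the latter by \eqref{H2}. On the set \eqref{spec},
$$
\tfrac12\xi_-\cdot\Lambda'\xi_-=\xi_-\cdot\Lambda'w-\tfrac12w\cdot\Lambda'w+O(K^{-2}).
$$
Hence the functions $(t,x_+)\mapsto e^{-itw\cdot\Lambda'w/2}F_{u,w}(t,x_+,c+t\Lambda'w)$ satisfy the assumptions of Lemma \ref{elliptic}. We apply that lemma and integrate in $c$. The result is
$$
\int|F_w|^2G'_B\lesssim\log K\sum_u\int|F_{u,w}|^2G'_{A_{u,w}}.
$$
Together with \eqref{minus}, this proves the proposition.
\qed

\section{Construction of the weights}\label{construct}

\subsection{Proof of Proposition \ref{MA}}

For a smooth real function $u$ on a domain in $\HH^n$, let $\Hs u$ be the hyperhermitian matrix for which $b^*(\Hs u(q))b$ is the Laplacian of $q'\mapsto u(q+bq')$ at $q'=0$. The function $u$ is {\it plurisubharmonic} if $\Hs u\ge0$. We write $\det$ for the Moore determinant and for its polarization, the mixed discriminant. We need three results of Alesker.
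\begin{itemize}
\item[(A1)] The mixed discriminant of non-negative matrices is non-negative \cite[Theorem 1.1.15]{A1}.
\item[(A2)] If $u_0,\dots,u_n$ are smooth and one of them has compact support, then $\int u_0\det(\Hs u_1,\dots,\Hs u_n)$ is symmetric in $u_0,\dots,u_n$ \cite[Section 2.1]{A1}.
\item[(A3)] If $f>0$ is smooth on a closed Euclidean ball, there is a plurisubharmonic $u$, smooth on the closed ball, with $\det\Hs u=f$ and $u=0$ on the boundary \cite[Theorem 0.1.4]{A2}.
\end{itemize}

Let $f:=\sum_if_i$, where $0\le f_i\le8^n$ is smooth on $\I^n$, equals $8^n$ on $B(z_ie_1,\ell+2)$, and vanishes outside $B(z_ie_1,\ell+3)$. For large $S$, use (A3) on $B(0,S)\subset\HH^n$ to solve
$$
\det\Hs u=f(\Im q)+S^{-4n}.
$$
Then $u\le0$. Moreover,
\begin{equation}\label{low}
u(q_0)\le-1\qquad\text{if }|q_0|\le S-1\text{ and }|\Im q_0-z_ie_1|\le\ell+1 .
\end{equation}
Indeed, at an interior maximum of $u-|q-q_0|^2$ on $B(q_0,1)$ we would have $0\le\Hs u\le8I$, hence $\det\Hs u\le8^n$. This is false, so the maximum is attained on the boundary.

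Let $0\le\chi_j\le1$, for $0\le j\le d$, be smooth functions on $\I$ which equal $1$ on the $2$-neighborhood of a set $E_j$ and vanish outside its $3$-neighborhood. Here $E_0=\{t_0e_1\}$, and $E_j=[-L,L]e_1$ for $j\ge1$. Let $\psi_j\le0$ be the Newtonian solution of $\Delta\psi_j=\chi_j$. Then
$$
|\psi_0(T)|\lesssim(1+|T-t_0e_1|)^{-1},\qquad|\psi_j|\lesssim\log L\quad(j\ge1).
$$
View $\chi_j$ and $\psi_j$ as functions of $\Im q_j$ on $\HH^n$. The $\psi_j$ are then plurisubharmonic, and $\det(\Hs\psi_0,\dots,\Hs\psi_d)=\frac1{n!}\prod_j\chi_j$.

We integrate by parts as in B\l ocki's inequality \cite{Bl}. Let $\kappa_0:\R\to[0,1]$ be smooth, non-decreasing, and zero near $0$. Put $\kappa_l(s):=\int_0^s\kappa_{l-1}$. For $l\ge1$, the function $\kappa_l(-u)$ has compact support, and $\Hs\kappa_l(-u)\ge-\kappa_{l-1}(-u)\Hs u$. So (A1) and (A2) give
$$
\int\kappa_l(-u)\det(\Hs\psi_j,\dots)\le\int|\psi_j|\,\kappa_{l-1}(-u)\det(\Hs u,\dots),
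$$
where the dots stand for any $n-1$ Hessians of smooth plurisubharmonic functions. Use this for $j=1,\dots,d$, and last for $j=0$. Letting $\kappa_0$ increase to $1_{(0,\infty)}$, we obtain
\begin{equation}\label{blocki}
\begin{aligned}
\int|u|^n\prod_j\chi_j&\lesssim(\log L)^d\int|\psi_0|\det\Hs u\\
&\lesssim(\log L)^d\Big(1+S^n\ell^C\sum_i\frac1{1+|t_i-t_0|}\Big).
\end{aligned}
\end{equation}

Convolve $\min\{-u,1\}$ with a mollifier supported in the unit ball of $\HH^n$. Average the result over translations by $a\in\R^n$ with $|a|\le S/2$. The functions obtained in this way are superharmonic on quaternionic lines and have uniformly bounded derivatives. As $S\to\infty$, a subsequence converges locally uniformly. The limit is invariant under real translations, so it defines a function $W\in\W_n$ with $W\le1$.

By \eqref{low}, $W=1$ on the balls $B(z_ie_1,\ell)$. By Jensen's inequality and \eqref{blocki}, the integral of $W^n$ over the unit neighborhood of $E_0\times\dots\times E_d$ is $\lesssim\ell^C(\log L)^d\sum_i(1+|t_i-t_0|)^{-1}$. It remains to note that $W_I(z)^n\lesssim\int_{|Y|\le1}W(ze_1+Y)^n\,dY$, by \eqref{H1}.
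\qed

\subsection{Proof of the Spreading Lemma}

The lemma is related to the product property of relative extremal functions in complex pluripotential theory \cite{EP}. We prove it by a barrier argument.

Fix one of the $n$ coordinates, and write $W(P;y)$ for the value of $W$ after $y\in\I$ has been added to that coordinate of $P$. Put $H(y):=1/|y|$, with $H(0)=\infty$. It suffices to find $G\in\W_n$ with
\begin{equation}\label{one}
W(P;y)\ge\min\{G(P),H(y)\}\qquad\text{for all }P,y,
\end{equation}
and with $G(P)=1$ whenever $W=1$ on $B(P,2)$. The lemma then follows by treating the $n$ coordinates one after the other.

\smallskip
\noindent{\bf Step 1.} Suppose first that $W\in\W_n$ is smooth and $W\ge\eta>0$; we do not require $W\le1$ here. Define
$$
G(P):=\min\{W(P;y):\ W(P;y)\le H(y)\}.
$$
The minimum is taken over a compact set which contains $y=0$, and \eqref{one} is clear.

Fix $P$, and put $h:=G(P)$. By \eqref{one}, $W(P;\cdot)\ge h$ on the ball $|y|\le1/h$, and the value $h$ is attained in this ball. By the minimum principle it is attained at a point $y_0$ of the boundary sphere, where $W=H=h$. Outside the ball, the minimum principle gives
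$$
W(P;\cdot)\ge\eta+(1-\eta/h)H,
$$
with equality at $y_0$. Comparing derivatives at $y_0$ from both sides of the sphere, we find that
\begin{equation}\label{lagrange}
\nabla_yW(P;y_0)=\vartheta\,\nabla H(y_0)\qquad\text{for some }0\le\vartheta\le1-\eta/h<1 .
\end{equation}
In particular, $\nu:=\nabla_y(W-H)(P;y_0)\ne0$. By the implicit function theorem, $G$ is upper semicontinuous. It is lower semicontinuous by compactness, hence continuous.

\smallskip
\noindent{\bf Step 2.} We show that $G$ is superharmonic along $P(q):=P+\Im(bq)$. Every real linear form on $\HH$ can be written as $q\mapsto\nu\cdot\Im(cq)$ with $c\in\HH$. So we can choose $c$ such that $W-H$, evaluated at $(P(q);y_0+\Im(cq))$, has vanishing gradient at $q=0$. The implicit function theorem then provides a smooth map
$$
y(q)=y_0+\Im(cq)+O(|q|^2)\quad\text{with}\quad W(P(q);y(q))=H(y(q)).
$$
Hence, near $q=0$,
$$
G(P(q))\le W(P(q);y(q))=\frac{W(P(q);y(q))-\vartheta H(y(q))}{1-\vartheta},
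$$
with equality at $q=0$.

By \eqref{lagrange}, the term $O(|q|^2)$ does not affect the Laplacian of the right-hand side at $q=0$. Once that term is dropped, $W$ is evaluated along a quaternionic line, where it is superharmonic, and $H(y_0+\Im(cq))$ is harmonic. So that Laplacian is non-positive.

Thus the continuous function $q\mapsto G(P(q))$ is touched from above, at every point, by a smooth function whose Laplacian at that point is non-positive. Such a function is superharmonic, because after subtracting a harmonic function and a positive multiple of $|q|^2$ it has no local minimum. Therefore $G\in\W_n$.

\smallskip
\noindent{\bf Step 3.} Now let $W\le1$ be any member of $\W_n$. Let $\varphi$ be a product of radial mollifiers, supported in $B(0,1/2)$. Apply Steps 1 and 2 to $W*\varphi+\eta$. The resulting functions $G_\eta$ decrease as $\eta\downarrow0$, and their limit $G_0$ retains the mean value inequalities. So $G:=G_0*\varphi$ belongs to $\W_n$, and $G\le G_0$. Since $W*\varphi\le W$, we obtain \eqref{one}.

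Suppose finally that $W=1$ on $B(P,2)$, and let $|P'-P|\le1/2$. Then $(W*\varphi)(P';y)=1$ for $|y|\le1$. By the minimum principle, $(W*\varphi)(P';y)\ge H(y)$ for $|y|\ge1$. So only points with $|y|\le1$ compete in the definition of $G_\eta(P')$, and $G_\eta(P')=1+\eta$. Hence $G(P)=1$.
\qed

\section{Weights which vary slowly: an orthogonality lemma}

It remains to record the standard fact that we used twice above.

\begin{lem}\label{orth}
Write the points of $\R^n$ as $(z',y)$ with $y\in\R^l$, and let $L\ge1$. Suppose that the spectra of the Schwartz functions $F_j$ in the variable $y$ lie in balls of radius $O(1/L)$ whose centers are $1/L$-separated. Suppose also that $w,w'\ge0$ satisfy
$$
w(z',y)\lesssim(1+|y-y'|/L)^{2n}\,w'(z',y')\qquad\text{for all }z',y,y' .
$$
Then $\int|\sum_jF_j|^2w\lesssim\sum_j\int|F_j|^2w'$.
\end{lem}

\begin{proof}
Fix $z'$, and tile $\R^l$ by cubes $Q$ of side length $L$. Let $\eta_Q$ be a Schwartz function adapted to $Q$, with $|\eta_Q|\ge1$ on $Q$ and spectrum in $B(0,1/L)$. The spectra of the functions $\eta_QF_j$ have bounded overlap. So by Plancherel's theorem,
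$$
\int\Big|\sum_jF_j\Big|^2w\,dy\lesssim\sum_j\int|F_j|^2\sum_Q\Big(\sup_Qw\Big)|\eta_Q|^2\,dy .
$$
By the assumption on the weights, the inner sum is $\lesssim w'(z',y)$. Integrate in $z'$.
\end{proof}

\end{document}
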